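\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\fX}{\mathfrak X}
\newcommand{\an}{\mathrm{an}}\newcommand{\red}{\mathrm{red}}
\newcommand{\et}{\text{\rm\'et}}

\begin{document}
\title{The monodromy isomorphism for tropical Dolbeault cohomology in top degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Liu's conjecture on the monodromy map of tropical Dolbeault cohomology in all bidegrees $(d,q)$, for smooth projective varieties of any dimension $d$ defined over a local field. We identify the groups concerned with the homology of the Berkovich space. The proof constructs Milnor symbols on the special fiber by averaging over finite fields.
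\end{abstract}

\section*{Contents}

\noindent Introduction

\noindent \S\ref{s:1}. Tropical Dolbeault cohomology

\noindent \S\ref{s:2}. Poincar\'e duality

\noindent \S\ref{s:3}. Surjectivity of the monodromy map

\noindent \S\ref{s:4}. Injectivity of the monodromy map

\noindent \S\ref{s:5}. Examples

\noindent \S\ref{s:6}. Symbols over finite fields

\noindent References

\section*{Introduction}

Let $K$ be the completed algebraic closure of a non-archimedean local field $K_0$, and let $X$ be a smooth projective variety of dimension $d$ over $K$, defined over a finite extension of $K_0$. The real differential forms of A.\ Chambert-Loir and A.\ Ducros \cite{CLD} on the Berkovich space $X^{\an}$ give Dolbeault cohomology groups $H^{p,q}(X)$. Y.\ Liu \cite{Li} defined a monodromy map $N\colon H^{p,q}(X)\to H^{p-1,q+1}(X)$.

Two basic questions about these groups are the following.

1. Liu's conjecture. It asserts that $N^{p-q}\colon H^{p,q}(X)\to H^{q,p}(X)$ is bijective for $p\ge q$. It plays the roles of both Hodge symmetry and the weight-monodromy conjecture in this theory.

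2. Finiteness and duality. We have $H^{0,q}(X)=H^q(X^{\an},\R)$. For $p>0$, one asks whether $H^{p,q}(X)$ is finite dimensional and dual to $H^{d-p,d-q}(X)$.

For curves, these were answered by P.\ Jell and V.\ Wanner \cite{JW} and by Jell \cite{Je3}. In higher dimension, Jell \cite{Je2} showed that $N^p$ is injective on $H^{p,0}(X)$ for $p=1$ and $p=d$. Liu (\cite{Li} Theorem 1.1) showed this for all $p$ in equal characteristic, and proved the case $(p,q)=(1,0)$ for strictly semistable reduction. Further examples are in \cite{Je4}. The analogue for smooth projective tropical varieties was treated by G.\ Mikhalkin and I.\ Zharkov \cite{MZ} and by O.\ Amini and M.\ Piquerez \cite{AP}. Their results do not apply to a general $X$, whose tropicalizations are singular.

In this paper, we answer both questions for $p=d$, in every dimension and with no assumption on the reduction. Theorem \ref{main} gives isomorphisms
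$$H_{d-q}(X^{\an},\R)\;\cong\;H^{d,q}(X)\;\xrightarrow[\cong]{\;N^{d-q}\;}\;H^{q,d}(X)\qquad(0\le q\le d).$$
It also gives the injectivity of $N^p$ on $H^{p,0}(X)$ for all $p$, including mixed characteristic. We do not prove the conjecture for $q<p<d$, nor for the more general fields and proper schemes which Liu allows.

The main step is to show that a $d$-cycle on a skeleton of $X^{\an}$ is a smooth $(d,0)$-form. This requires Milnor symbols with prescribed singularities on the strata of the special fiber. On a curve they exist because a divisor class of degree zero over a finite field is torsion, a fact used in this way by A.\ Thuillier \cite{Th} and in \cite{Je3}, \cite{Li}. In higher dimension we obtain them from the Lang--Weil estimate and an $L^2$-argument in the spirit of H.\ Garland \cite{Ga}. The surjectivity of $N^{d-q}$ then follows by induction on hypersurfaces, and its injectivity from the hard Lefschetz theorem.

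\section{Tropical Dolbeault cohomology}\label{s:1}

\begin{para}\label{notation}
Let $K_0^a$ be the algebraic closure of $K_0$ in $K$, let $K^\circ$ be the valuation ring of $K$, and let $k$ be its residue field. Thus $k$ is an algebraic closure of a finite field. Varieties over $K$ are integral and separated. They and their morphisms are understood to be defined over $K_0^a$.

We call $x\in X^{\an}$ {\it generic} if it lies over the generic point of $X$. For distinct generic points $x_1,\dots,x_b$, the rational functions defined over $K_0^a$ are dense in $\prod_i\cH(x_i)$, by the approximation theorem for absolute values.
\end{para}

\begin{para}\label{forms}
We recall the properties of the sheaves of forms $\cA^{p,q}$ from \cite{CLD}, \cite{Gu}, \cite{Je1} and \cite{Li}. Let $X$ be a smooth variety of dimension $d$. For invertible analytic functions $f_i$, put
$$[f_1,\dots,f_p]=d'\log|f_1|\wedge\dots\wedge d'\log|f_p|.$$

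(1) Locally, a form is the pullback of a superform on $\R^n$ by a map $(\log|f_i|)_i$. The image of a compact analytic domain under this map is a polyhedral complex of dimension $\le d$. The form vanishes on the domain if and only if the superform vanishes on each cell. Hence vanishing can be tested on a finite covering by closed analytic domains. We have $[f,1-f]=0$, and the germ of $[f]$ at $x$ depends only on the class of $f$ in
$$M_x=\cH(x)^\times/K^\times\{a:|a-1|<1\}.$$

(2) There are smooth partitions of unity, and $(\cA^{p,\bullet},d'')$ is a resolution of a sheaf $\cT^p$. We have $\cT^p=\cT^p_\Z\otimes\R$, where $\cT^p_\Z$ is generated by the $[f_1,\dots,f_p]$ (\cite{Li} Proposition 3.4). In particular, $\cT^0=\R$. We write $H^{p,q}(X)$ for the $d''$-cohomology of global forms. ``Closed'' and ``exact'' refer to $d''$.

(3) Compactly supported $(d,d)$-forms can be integrated. Stokes' formula holds, and pullback by a finite flat morphism multiplies the integral by the degree.

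(4) The map $N\colon\cA^{p,q}\to\cA^{p-1,q+1}$ is the even derivation which kills $\cA^{0,\bullet}$ and sends $d'h$ to $d''h$ for smooth functions $h$. It commutes with $d''$, and $N(d'd''h)=0$.

(5) For a non-zero closed $(p,0)$-form $\alpha$ on an open set, there is a compactly supported $(d-p,d)$-form $\rho$ with $\int\alpha\wedge\rho\ne0$. Indeed, on a tropical chart given by an embedding in a torus, the integral is a sum with positive weights over the cells of a complex of pure dimension $d$. For the same reason, $\int\alpha\wedge N^d\alpha\ne0$ if $X$ is proper, $\alpha$ is global and $p=d$, since the integrand is a square up to a fixed sign.
\end{para}

\begin{conj}[\cite{Li} Conjecture 5.2]
Let $X$ be a proper smooth scheme over a complete algebraically closed non-archimedean field whose residue field is algebraic over a finite field. Then $N^{p-q}\colon H^{p,q}(X)\to H^{q,p}(X)$ is bijective for $p\ge q$.
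\end{conj}

\begin{thm}\label{main}
Let $X$ be a smooth projective variety of dimension $d$ as in $\ref{notation}$, and let $0\le p,q\le d$.

$(1)$ Integration gives a perfect pairing $H^{d,q}(X)\times H^{0,d-q}(X)\to\R$ of finite dimensional spaces.

$(2)$ The map $N^{d-q}\colon H^{d,q}(X)\to H^{q,d}(X)$ is bijective.

$(3)$ The map $N^p\colon H^{p,0}(X)\to H^{0,p}(X)$ is injective.
\end{thm}

The case $d=0$ is trivial. The following lemma takes care of the non-generic points.

\begin{lem}\label{local}
Let $X$ be a smooth variety of dimension $d$.

$(1)$ For a smooth locally closed $C\subset X$ and $x\in C^{\an}$, the restriction $\cA^{p,q}_{X,x}\to\cA^{p,q}_{C,x}$ is bijective.

$(2)$ If $x$ is not generic, then $\cA^{p,q}_{X,x}=0$ when $p=d$ or $q=d$, and $x$ has a basis of open neighborhoods $U$ with $H^*_c(U,\R)=0$.

$(3)$ For a dense Zariski open $j\colon X^\circ\to X$, we have $\R\cong Rj^{\an}_*\R$.

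Here $C$ and $X^\circ$ need not be defined over $K_0^a$.
\end{lem}

\begin{proof}
Let $c$ be the codimension of $C$. Near $x$, take an \'etale map $X\to\mathbb A^d$ under which $C$ is the inverse image of $\mathbb A^{d-c}$. The germs $(X^{\an},x)$ and $((C\times\mathbb A^c)^{\an},(x,0))$ are \'etale over the same germ and have the same residue field. By \cite{Be2} Theorem 3.4.1, they are isomorphic, compatibly with $C$. So $x$ has a basis of neighborhoods $W\times\mathbb D^c$, with $W$ open in $C^{\an}$ and $\mathbb D$ an open disc.

Any unit $f$ satisfies $|f|=|f\circ\mathrm{pr}_W|$ near $x$. This proves (1). A non-generic point lies on such a $C$ with $c>0$. An open disc over any complete field has $H_c^*=0$, as its one-point compactification is a tree. Projecting along one factor $\mathbb D$, we get (2).

For (3), by stratifying the complement, we may assume $X^\circ=X\setminus C$. The torus action retracts $W\times\mathbb D^c$ by deformation onto the topological product $W\times[0,r)^c$, and $W\times(\mathbb D^c\setminus0)$ onto $W\times([0,r)^c\setminus0)$ (\cite{Be1} Section 6.1). Both are homotopy equivalent to $W$.
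\end{proof}

\section{Poincar\'e duality}\label{s:2}

\begin{para}
Let $X$ be a smooth variety of dimension $d\ge1$. For an open $U\subset X^{\an}$, let $\cD^q(U)$ be the full linear dual of $\cA_c^{0,d-q}(U)$. By partitions of unity, $\cD^\bullet$ is a complex of fine sheaves, and
$$H^q(\cD^\bullet(U))=H_c^{d-q}(U,\R)^*.$$
With suitable signs, integration defines a map of complexes $\cA^{d,\bullet}\to\cD^\bullet$.
\end{para}

\begin{thm}\label{PD}
The map $\cA^{d,\bullet}\to\cD^\bullet$ is a quasi-isomorphism.
\end{thm}

For projective $X$, the spaces $H^i(X^{\an},\R)$ are finite dimensional (\cite{Be4}). So Theorem \ref{main} (1) follows by taking global sections. The proof of Theorem \ref{PD} occupies the rest of this section. It uses Proposition \ref{symbol}, which is proved in Section \ref{s:6}.

\begin{para}\label{cycle}
Let $Y$ be a connected smooth projective $k$-scheme of dimension $e$. Let $D$ be a strict normal crossing divisor on $Y$, with components $D_j$ and local equations $t_j$. A {\it cycle} on $(Y,D)$ is a real function $z(j_1,\dots,j_e;y)$, defined for distinct indices and $y\in D_{j_1}\cap\dots\cap D_{j_e}$, which is alternating in the indices and satisfies
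$$\sum_{j\ne j_2,\dots,j_e}\ \sum_{y\in\Gamma\cap D_j}z(j,j_2,\dots,j_e;y)=0$$
for every component $\Gamma$ of every curve $D_{j_2}\cap\dots\cap D_{j_e}$.

For a closed point $y$, let $I_y\subset K^M_e(k(Y))\otimes\R$ be the span of the symbols which have an entry in $\cO_{Y,y}^\times$.
\end{para}

\begin{prop}\label{symbol}
For every cycle $z$ on $(Y,D)$, there is $\beta\in K^M_e(k(Y))\otimes\R$ such that
$$\beta\equiv z(j_1,\dots,j_e;y)\,\{t_{j_1},\dots,t_{j_e}\}\pmod{I_y}$$
whenever $y$ lies on $e$ components $D_{j_1},\dots,D_{j_e}$, and $\beta\in I_y$ for all other closed points $y$.
\end{prop}

\begin{lem}\label{pull}
Let $f\colon V'\to V$ be a proper surjective generically finite morphism of smooth varieties. For every open $U\subset V^{\an}$, the map $H^i_c(U,\R)\to H^i_c(f^{-1}U,\R)$ is injective.
\end{lem}

\begin{proof}
Let $F''$ be a normal closure of $K(V')/K(V)$, with automorphism group $G$. Over a small dense open $j\colon V^\circ\to V$, the normalization $\pi\colon V''\to V^\circ$ in $F''$ is the composite of a $G$-torsor and a finite radicial map, and it factors through the finite map $f^\circ=f|_{f^{-1}V^\circ}$. On the analytic spaces, $(\pi_*\R)^G=\R$. Averaging over $G$ and using Lemma \ref{local} (3), we get
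$$Rf_*\R\to Rj_*f^\circ_*\R\to Rj_*\pi_*\R\to Rj_*\R=\R.$$
This is a retraction of $\R\to Rf_*\R$.
\end{proof}

\begin{para}\label{model}
We check Theorem \ref{PD} at a point $x$. By Lemma \ref{local} (2), we may assume that $x$ is generic. Then $x$ has a basis of neighborhoods
$$U=\{|g_1|<1,\dots,|g_n|<1\}\subset V^{\an},$$
where $V\subset X$ is affine open and the $g_i$ generate $\cO(V)$. (A condition $|g|>1$ is put in this form by inverting $g$.) By density, we may take these data over a finite extension of $K_0$, with a prime element $\varpi$.

Take the closure of $V$ in $\mathbb P^n$ over the valuation ring of that extension, and blow up the ideal $(g_1,\dots,g_n,\varpi)$. By \cite{dJ} Theorem 6.5, the result has a projective strictly semistable alteration over a finite extension, with geometrically irreducible generic fiber. Let $\fX'$ be its base change to $K^\circ$, let $X'$ be the generic fiber, and let $f$ be the alteration. Let $Y_i$ be the components of the special fiber $\fX'_k$, and let $t_i$ denote a local equation of $Y_i$. Then
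$$U':=f^{-1}(U)=\red^{-1}(Z),$$
where $Z$ is the support of a vertical divisor, hence a union of some $Y_i$.

Let $S\subset X'^{\an}$ be the skeleton, which is the dual complex of $\fX'_k$. There is a retraction $\tau\colon X'^{\an}\to S$, given locally by the $\log|t_i|$, which is homotopic to the identity along its fibers (\cite{Be3} Theorem 5.2). We have $U'=\tau^{-1}(\Omega)$, where $\Omega$ is the union of the open simplices whose strata lie in $Z$. Hence
$$H^i_c(U',\R)=H^i_c(\Omega,\R).$$
\end{para}

\begin{para}
We show that $\cD^\bullet$ is exact at $x$ in positive degrees. We add a general hyperplane, as is done for boundary complexes in \cite{Ha}.

Let $\mathfrak H$ be a hyperplane section of $\fX'$ transversal to all strata of $\fX'_k$, and let $H$ be its generic fiber. Then $\mathfrak H$ is strictly semistable. It meets every closed stratum of dimension $\ge1$, and the intersection is connected for strata of dimension $\ge2$. So the map from the cellular cochain complex computing $H^*_c(U',\R)$ to that computing $H^*_c(U'\cap H^{\an},\R)$ is bijective in degrees $\le d-2$ and injective in degree $d-1$. It is therefore injective on $H^i_c$ for $i<d$. That is,
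$$H^i_c(U'\setminus H^{\an},\R)\to H^i_c(U',\R)$$
is zero for $i<d$. By Lemma \ref{pull}, $H^i_c(U\setminus f(H)^{\an},\R)\to H^i_c(U,\R)$ is zero too. Since $x\notin f(H)^{\an}$, this proves the assertion.
\end{para}

\begin{para}\label{adapted}
In degree $0$, the map $\cT^d\to\cD^0$ is injective by \ref{forms} (5). It remains to show that every $T\in H^d_c(U,\R)^*$ comes from $\cT^d$ near $x$.

By Lemma \ref{pull}, $T$ extends to $T'\in H^d_c(U',\R)^*$. This is a simplicial $d$-cycle of $\Omega$. We write its coefficients as $z(i_0,\dots,i_d;y)$, where $y\in Z$ is a point of $Y_{i_0}\cap\dots\cap Y_{i_d}$. For such $y$, put
$$\alpha_y=z(i_0,\dots,i_d;y)\,[t_{i_1},\dots,t_{i_d}].$$
For the other closed points $y\in Z$, put $\alpha_y=0$.

Call a linear combination of forms $[h_1,\dots,h_d]$ {\it negligible at $y$} if each term has an entry in $\cO_{\fX',y}^\times$. Such a form vanishes, where it is defined, on $\red^{-1}(O)$ for a small affine neighborhood $O$ of $y$ in $\fX'_k$. Since $t_{i_0}\cdots t_{i_d}$ is a constant times a unit, $\alpha_y$ is independent of the order of the indices and of the local equations, up to negligible forms. Also, $\alpha_y$ is negligible at all other closed points near $y$.

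Call a section $\alpha$ of $\cT^d$ over an open $W\subset U'$ {\it adapted} if each closed point $y\in Z$ has an affine neighborhood $O_y$ with $\alpha=\alpha_y$ on $W\cap\red^{-1}(O_y)$. Finitely many $O_y$ cover $Z$. Hence there is at most one adapted section over $W$.
\end{para}

\begin{lem}\label{exists}
There is an adapted section over $U'$.
\end{lem}

\begin{proof}
By uniqueness, it suffices to find one near each $x'\in U'$. Put $\xi=\red(x')$. Let $Y_{i_0},\dots,Y_{i_{d-e}}$ be the components through $\xi$, and let $Y\subset Z$ be the component of their intersection which contains $\xi$. It has dimension $e$.

If $h_1,\dots,h_m\in\cO_{\fX',\xi}^\times$ have algebraically dependent images in $k(\xi)$, then $[h_1,\dots,h_m]=0$ near $x'$. Indeed, lift a polynomial relation. At every point near $x'$, two of its terms have the same absolute value, so $(\log|h_i|)_i$ takes values in a finite union of hyperplanes. It follows that
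$$\iota\colon K^M_e(k(\xi))\otimes\R\to\cT^d_{x'},\qquad
\{\bar h_1,\dots,\bar h_e\}\mapsto[t_{i_1},\dots,t_{i_{d-e}},h_1,\dots,h_e]$$
is well defined and independent of the local equations $t_i$. It also follows that $\iota=0$ unless $\xi$ is the generic point of $Y$.

If $\xi$ is not the generic point of $Y$, put $\alpha=0$. If it is, the other $Y_j$ cut out a strict normal crossing divisor $D$ on $Y$, and $z(i_0,\dots,i_{d-e},j_1,\dots,j_e;y)$ is a cycle on $(Y,D)$. In this case take $\beta$ as in Proposition \ref{symbol} and put $\alpha=\iota(\beta)$.

In both cases, for each closed point $y$ of the closure $\overline{\{\xi\}}$, the germ of $\alpha-\alpha_y$ at $x'$ is negligible at $y$. So $\alpha=\alpha_y$ on $W_y\cap\red^{-1}(O_y)$, for some neighborhoods $W_y$ of $x'$ and $O_y$ of $y$. Choose finitely many $O_y$ which cover $\overline{\{\xi\}}$. Then $\alpha$ is adapted on the intersection of the corresponding $W_y$ with the open set $\red^{-1}(\overline{\{\xi\}})$.
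\end{proof}

\begin{para}
We finish the proof of Theorem \ref{PD}. Let $\alpha$ be the section of Lemma \ref{exists}. For $y\in Z$ lying on $d+1$ components, $(t_{i_1},\dots,t_{i_d})$ identifies $\red^{-1}(y)$ with the part of $(\mathbb G_m^d)^{\an}$ over an open simplex. The space $H^d_c(U',\R)$ is spanned by the forms
$$\rho=h\,d''\log|t_{i_1}|\wedge\dots\wedge d''\log|t_{i_d}|,$$
where $h$ is a bump function of integral $1$ on such a simplex. Up to signs which depend only on $d$, both $T'(\rho)$ and $\int\alpha\wedge\rho$ equal $z(i_0,\dots,i_d;y)$. So after a change of sign, $\alpha$ represents $T'$.

We descend $\alpha$. Take $F''$, $G$ and $\pi\colon V''\to V^\circ$ as in the proof of Lemma \ref{pull}, with $V^\circ$ so small that $V''$ is smooth. Let $\alpha''$ be the sum of the $G$-translates of the pullback of $\alpha$ to $V''$. By approximation, the $G$-equivariant map
$$K^M_d(F'')\otimes\R\to{\textstyle\bigoplus}_{\pi(x'')=x}\ \cT^d_{x''}$$
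is surjective. By the norm map, the $G$-invariants on the left come from $K^M_d(K(X))\otimes\R$. Hence $\alpha''=\pi^*\alpha_0$ near $\pi^{-1}(x)$, for some $\alpha_0\in\cT^d_x$. For $\rho\in\cA^{0,d}$ supported near $x$, \ref{forms} (3) gives
$$[F'':K(X)]\int\alpha_0\wedge\rho=\int\alpha''\wedge\pi^*\rho=|G|\,[F'':K(X')]\;T(\rho).$$
Thus a multiple of $\alpha_0$ represents $T$ near $x$. \qed
\end{para}

\section{Surjectivity of the monodromy map}\label{s:3}

In this section and the next, $X$ is smooth projective of dimension $d$, and $L$ is a very ample line bundle on $X$ defined over $K_0^a$.

\begin{prop}\label{surj}
The map $N^{d-q}\colon H^{d,q}(X)\to H^{q,d}(X)$ is surjective.
\end{prop}

\begin{para}
We use induction on $d$ and, for fixed $X$, on $q$. For $q=0$, the map is injective by \ref{forms} (5), and the two spaces have the same finite dimension by Theorem \ref{main} (1). Assume $q\ge1$ from now on.

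Call a rational function {\it admissible} if it is a quotient $s/s'$ of two sections of a power of $L$, defined over $K_0^a$, whose divisors are smooth. By Bertini's theorem and \ref{notation}, admissible functions are dense in $\prod_i\cH(x_i)$ for any distinct generic points $x_i$.

By Lemma \ref{local} (2), the support of a form $\rho\in\cA^{q-1,d}(X^{\an})$ consists of generic points. So $[f]\wedge\rho$ is a global $(q,d)$-form for every admissible $f$. By partitions of unity, such forms span $\cA^{q,d}(X^{\an})$.
\end{para}

\begin{lem}\label{gysin}
If $f$ is admissible and $\rho$ is exact, the class of $[f]\wedge\rho$ lies in $N^{d-q}H^{d,q}(X)$.
\end{lem}

\begin{proof}
Write $f=s/s'$ and $\rho=d''c$. Let $C$ be the divisor of $s$. The form $c|_C$ has bidegree $(q-1,d-1)$, so it is closed. By induction,
$$c=N^{d-q}\omega+d''\eta,\qquad d''\omega=0$$
on $C^{\an}$, with $\omega$ of bidegree $(d-1,q-1)$. By Lemma \ref{local} (1) and compactness, $\omega$, $\eta$ and these equalities extend to a neighborhood $W$ of $C^{\an}$. We take $W$ disjoint from the support of $\rho$.

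Fix a smooth metric on the power of $L$ in question, with curvature form $c_1$. Let $\chi$ be a smooth function with support in $W$ which is $1$ near $C^{\an}$. Put
$$u=(1-\chi)\log\|s\|,\qquad\theta=c_1+d'd''u.$$
Then $u$ is smooth on $X^{\an}$. The form $\theta$ is closed, has support in $W$, and satisfies $N\theta=0$. Hence
$$\theta\wedge c=N^{d-q}(\theta\wedge\omega)+d''(\theta\wedge\eta)$$
on $X^{\an}$, and $\theta\wedge\omega$ is a closed $(d,q)$-form.

Define $u'$ and $\theta'$ in the same way from $s'$, using the same metric. Then $g=u-u'$ equals $\log|f|$ near the support of $\rho$. Modulo exact forms,
$$[f]\wedge\rho=d'g\wedge d''c\equiv d''d'g\wedge c=(\theta'-\theta)\wedge c.$$
This proves the lemma.
\end{proof}

\begin{para}
We finish the proof of Proposition \ref{surj}. Let $\lambda$ be a linear form on $H^{q,d}(X)$ which kills the image of $N^{d-q}$. By Lemma \ref{gysin}, $\rho\mapsto\lambda([f]\wedge\rho)$ is an element $\lambda_f$ of $H^{q-1,d}(X)^*$. This space is finite dimensional by induction on $q$. It is enough to show that $\lambda_f$ vanishes near each generic point $x$, that is, on the forms supported in some neighborhood of $x$.

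By the Poincar\'e lemma, every class in $H^{q-1,d}(X)$ has a representative which is zero near $x$. So an element of $H^{q-1,d}(X)^*$ which vanishes near every generic point other than $x$ is zero. By finite dimensionality, finitely many such points $x_1,\dots,x_b$ suffice for this test.

Choose an admissible $f'$ with $|f'|=|f|$ near $x$ and $|f'|=1$ near each $x_i$. Then $\lambda_{f'}=0$, and $\lambda_f=\lambda_{f'}$ near $x$. Hence $\lambda=0$. \qed
\end{para}

\section{Injectivity of the monodromy map}\label{s:4}

\begin{prop}\label{lower}
We have $\dim H^{q,d}(X)\ge\dim H^{d-q}(X^{\an},\R)$.
\end{prop}

We compare $\cT^q$ with \'etale cohomology. Fix a prime $\ell$ invertible in $k$, and put $\Lambda=\Z/\ell^n$.

\begin{lem}\label{weight}
Let $F$ be a field over $k$ and let $\nu\in\bigwedge^jF^\times$. Assume that $\nu$ maps to $0$ in $\bigwedge^j(\Gamma_w\otimes\Q)$ for every valuation $w\colon F^\times\to\Gamma_w$. Then the Galois symbol of $\nu$ in $H^j(F,\Lambda(j))$ is zero.
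\end{lem}

\begin{proof}
The case $j=0$ is trivial. Since valuations extend, we may assume that $F$ is the function field of a smooth $k$-scheme $U$ on which the entries of $\nu$ are units. Then $\nu$ has a class in $H^j_{\et}(U,\Z_\ell(j))$.

This class is torsion. To see it, by shrinking $U$ and using \cite{dJ} and the trace, we may assume that $U$ is the complement of a strict normal crossing divisor in a smooth projective scheme. All data are defined over a finite field, and the class is fixed by Frobenius. Its residue along a stratum of codimension $j$ is the image of $\nu$ under a valuation with values in $\Z^j$, and so is zero. On the kernel of these residues in $H^j_{\et}(U,\Q_\ell(j))$, Frobenius has negative weights (\cite{De}). This proves the claim.

The rest is an argument of S.\ Bloch and V.\ Srinivas \cite{BS}. A torsion class is the Bockstein image of a class in $H^{j-1}_{\et}(U,\Z/\ell^m(j))$ for some $m$. By the norm residue theorem \cite{Vo}, the latter is, up to twist, a sum of symbols on a smaller $U$. There it lifts to $\Z_\ell$-coefficients, so its Bockstein image vanishes.
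\end{proof}

\begin{lem}\label{factor}
Let $\varepsilon$ be the map from the \'etale site of $X^{\an}$ to its topological space. The Galois symbol $(\cO^\times)^{\otimes q}\to R^q\varepsilon_*\Lambda(q)$ factors through $\cT^q_\Z$.
\end{lem}

\begin{proof}
The stalk of the target at $x$ is $H^q(\cH(x),\Lambda(q))$ (\cite{Be2}). The Galois symbol factors through $\bigwedge^qM_x$, because the kernel of $\cH(x)^\times\to M_x$ is $\ell$-divisible and contains $-1$. Let $\nu\in\bigwedge^qM_x$ map to zero in $\cT^q_x$. By density, we may represent its entries by algebraic units $f_1,\dots,f_b$.

Let $F$ be the residue field of $\cH(x)$, and let $w$ be a valuation of $F$. Let $v$ be the composite valuation of $\cH(x)$, with value group $\Gamma_v\supset\Gamma_K$. We claim that
$$v(\nu)=0\quad\text{in }{\textstyle\bigwedge^q}((\Gamma_v/\Gamma_K)\otimes\Q).$$
The form attached to $\nu$ vanishes on a compact neighborhood $B=\{|g_i|\le1\}$ in an affine open set, with algebraic $g_i$ and $|g_i(x)|<1$. The tropicalization of $B$ by $(f_1,\dots,f_b)$ is a finite union $\Pi$ of polyhedra, defined by inequalities with integer slopes and constants in $\Gamma_K$. The alternating form $\nu$ vanishes on the tangent space of each of them. The statement that $(v(f_i))_i$ lies in $\Pi$ at every $K$-point of $B$ is of first order. By model completeness of algebraically closed valued fields (\cite{Ro}), it holds for the $(\cH(x),v)$-valued point $x$. So modulo $\Gamma_K$, the vector $(v(f_i))_i$ satisfies the linear equations of one of those tangent spaces. This proves the claim.

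We have an exact sequence
$$0\to F^\times/k^\times\to M_x\to|\cH(x)^\times|/|K^\times|\to0,$$
whose last term is torsion free. Lift a basis of the subgroup of the last term generated by the $f_i$ to elements $u_1,\dots,u_a$ of $M_x$. Then $\nu=\sum_Iu_I\wedge\nu_I$, with $\nu_I$ coming from $\bigwedge^{q-|I|}F^\times$. The $v(u_i)$ are independent modulo $\Gamma_K+\Gamma_w$. So the claim gives $w(\nu_I)=0$ for all $I$ and $w$. By Lemma \ref{weight}, the Galois symbol of each $\nu_I$ is zero. Hence so is that of $\nu$.
\end{proof}

\begin{para}
We prove Proposition \ref{lower}. Let $\kappa\in H^1(X^{\an},\cO^\times)$ be the class of $L$. Consider the map
$$H^{d-q}(X^{\an},\Z)\to H^d(X^{\an},\cT^q_\Z),\qquad c\mapsto\kappa^q\cup c.$$
Since $X^{\an}$ is compact, these groups become $H^{d-q}(X^{\an},\R)$ and $H^{q,d}(X)$ after tensoring with $\R$. So it is enough to show that any $c$ in the kernel is torsion.

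The topological space $X^{\an}$ has cohomological dimension $\le d$ (\cite{Be1}). Hence the Leray spectral sequence of $\varepsilon$ has an edge map
$$H^d(X^{\an},R^q\varepsilon_*\Lambda(q))\to H^{d+q}_{\et}(X,\Lambda(q)).$$
By multiplicativity, it sends the Galois symbol of $\kappa^q\cup c$ to $\pm c_1(L)^q\cup\varepsilon^*c$. By Lemma \ref{factor}, this class is zero for all $n$. The hard Lefschetz theorem (\cite{De}) then gives $\varepsilon^*c=0$ in $H^{d-q}_{\et}(X,\Q_\ell)$. For a variety defined over a local field, $H^i(X^{\an},\Q_\ell)\to H^i_{\et}(X,\Q_\ell)$ is injective (\cite{Be4} Section 1; see also \cite{Li} Lemma 4.7). So $c$ is torsion. \qed
\end{para}

\begin{para}
We finish the proof of Theorem \ref{main}. Part (2) follows from part (1) and Propositions \ref{surj} and \ref{lower}.

For (3), let $\omega\in H^{p,0}(X)$ with $N^p\omega$ exact. Let $\alpha$ be a closed $(d,d-p)$-form. For $0\le i<p$, the form $N^i\alpha\wedge N^{p-1-i}\omega$ has first degree $d+1$ and so is zero. Applying the derivation $N$ to these forms, we obtain
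$$\int N^p\alpha\wedge\omega=(-1)^p\int\alpha\wedge N^p\omega=0.$$
By (2), it follows that $\int\rho\wedge\omega=0$ for all $(d-p,d)$-forms $\rho$. Hence $\omega=0$ by \ref{forms} (5). \qed
\end{para}

\section{Examples}\label{s:5}

\begin{para}
For every $X$ as in Theorem \ref{main}, integration is an isomorphism $H^{d,d}(X)\cong\R$. If $X$ has good reduction, then $X^{\an}$ is contractible, and so $H^{d,q}(X)=H^{q,d}(X)=0$ for $q<d$.
\end{para}

\begin{para}
Let $X$ be an abelian variety of toric rank $t$. Then $X^{\an}$ has the homotopy type of a real torus of dimension $t$. Hence $H^{d,q}(X)$ and $H^{q,d}(X)$ have dimension $\binom t{d-q}$.
\end{para}

\begin{para}
Assume that $X$ has a strictly semistable model whose dual complex is a $d$-sphere, $d\ge1$. Then $X^{\an}$ carries a non-zero closed smooth $(d,0)$-form, unique up to a scalar. No condition on the geometry of the components is needed.
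\end{para}

\begin{para}
Some hypothesis on the residue field is necessary. Over the completed algebraic closure of $\mathbb C((t))$, there is a curve with $H^{1,0}=0$ and $\dim H^{0,1}=2$ (\cite{Li} Remark 5.3).
\end{para}

\section{Symbols over finite fields}\label{s:6}

Here we prove Proposition \ref{symbol}. The case $e=0$ is trivial, so let $e\ge1$. This section is independent of the others except for \ref{cycle}.

\begin{para}\label{good}
Choose a line bundle $L$ on $Y$ such that all $L(-D_j)$ are very ample and $H^0(Y,L)$ surjects onto the sections over every finite subscheme of length $\le8$. Put $r=\dim|L|$ and $n=L^e$. Choose general $D'_j\in|L(-D_j)|$ and put $E_j=D_j+D'_j\in|L|$. Then $E=\sum_jE_j$ has strict normal crossings. Put
$$Y^\circ=Y\setminus{\textstyle\bigcup}_j(D_j\cap D_j').$$
We call the $E_j$ the {\it special} members of $|L|$. A {\it stratum} is $Y$ or a connected component of an intersection of components of $E$.

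A finite set of members of $|L|$ is {\it good} if the following holds for every stratum $W$ and all distinct non-special members $A_1,\dots,A_i$ of the set: the scheme $W\cap A_1\cap\dots\cap A_i$ is smooth of dimension $\dim W-i$ if this number is positive, and is finite otherwise. A good tuple is an ordered good set.

The intersection of a good $(e-1)$-tuple is a reduced curve with smooth components. It is smooth on $Y^\circ$ and has only finitely many points outside $Y^\circ$. By Bertini's theorem, a good set stays good when we add a general member through at most three given points.
\end{para}

\begin{para}\label{chains}
A {\it corner} $(A_1,\dots,A_e;y)$ consists of a good tuple and a point $y\in Y^\circ(k)$ at which the $A_i$ are smooth and meet transversally. Let $\mathcal C$ be the real vector space generated by the corners, subject to alternation in the $A_i$. Consider the following elements of $\mathcal C$.

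(i) $\sum_i(-1)^i(A_0,\dots,\widehat{A_i},\dots,A_e;y)$, where $(A_0,\dots,A_e)$ is good and each term is a corner.

(ii) $\sum_{\epsilon\in\{0,1\}^e}(-1)^{|\epsilon|}\sum_y(A_1^{\epsilon_1},\dots,A_e^{\epsilon_e};y)$. Here the $2e$ members $A_i^0,A_i^1$ form a good set, each $A_1^{\epsilon_1}\cap\dots\cap A_e^{\epsilon_e}$ is transversal and lies in $Y^\circ$, and $y$ runs over this intersection.

Map $\mathcal C$ to $\bigoplus_y(K^M_e(k(Y))\otimes\R)/I_y$ by sending a corner to the symbol of local equations $\{a_1,\dots,a_e\}$ at $y$. The elements (i) map to zero. Indeed, $a_0=\sum_{i\ge1}w_ia_i$ with units $w_i$, and so $\{w_1a_1/a_0,\dots,w_ea_e/a_0\}=0$ (\cite{Mi} Lemma 1.3). An element (ii) has the same image as the global symbol $\{f_1,\dots,f_e\}$, where $\operatorname{div}f_i=A_i^0-A_i^1$.

Regard the cycle $z$ as an element of $\mathcal C$, replacing $D_j$ by $E_j$. It suffices to show that $z$ lies in the span of (i) and (ii). So let $\varphi$ be a linear form on $\mathcal C$ which kills (i) and (ii). We must prove $\varphi(z)=0$.

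Let $v(A_1,\dots,A_{e-1};\Gamma)$ be any alternating function of a good tuple and a component $\Gamma$ of its intersection. Put
$$\delta v(A_1,\dots,A_e;y)=\sum_i(-1)^{i-1}v(A_1,\dots,\widehat{A_i},\dots,A_e;\Gamma_i),$$
where $\Gamma_i$ is the component through $y$. The form $\delta v$ kills (i) formally. It kills (ii) because $A_i^0$ and $A_i^1$ have the same degree on each curve. It kills $z$ because $z$ is a cycle. So we are free to subtract such forms from $\varphi$.
\end{para}

\begin{prop}\label{step}
Let $E_J$ be a tuple of $j<e$ special members. Assume that $\varphi$ vanishes on all corners with fewer than $j$ special members. Then there is a function $v$, supported on tuples whose special members are exactly those of $E_J$, such that $\varphi=\delta v$ on the corners whose special members are exactly those of $E_J$.
\end{prop}

\begin{para}
This implies Proposition \ref{symbol}. Subtracting $\delta v$ changes $\varphi$ only on corners which contain all of $E_J$. So by induction on $j$, we may assume that $\varphi$ vanishes on all corners with fewer than $e$ special members. For a corner $(E_J;y)$ with $e$ special members, apply (i) with a general $A_0$ through $y$. We get $\varphi=0$, and hence $\varphi(z)=0$.

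We prove Proposition \ref{step} in \ref{count}--\ref{end}. Let $\F_Q\subset k$ be a large finite field over which $Y$, $L$ and all strata are defined. The implied constants below depend only on $(Y,L,E)$.
\end{para}

\begin{lem}\label{count}
Let $\Gamma_a$ be distinct smooth geometrically irreducible curves in $Y$ over $\F_Q$, of degrees $n_a$ with $\sum n_a\le2n$. Let $Z\subset Y(\F_Q)$ with $|Z|\le3$. The number of $B\in|L|(\F_Q)$ which contain $Z$ and meet each $\Gamma_a$ in $n_a$ distinct rational points is
$$Q^{r-|Z|}\prod_a\frac1{(n_a-|Z\cap\Gamma_a|)!}\,\bigl(1+O(Q^{-1/2})\bigr).$$
The same holds if $B$ must also avoid a bounded number of given points outside $Z$, and extend one or two given good sets of size $<e$ to larger good sets.
\end{lem}

\begin{proof}
The members through $Z$ form a projective space $P$ of dimension $r-|Z|$. Those transversal to all $\Gamma_a$ form a dense open subset. Over it, the orderings of the sets $(B\cap\Gamma_a)\setminus Z$ form a torsor under a product of symmetric groups. We show that the geometric monodromy group is the whole product.

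The triples $(B,y,y')$ with distinct $y,y'\in(B\cap\Gamma_a)\setminus Z$ form an open subset of a projective bundle over an irreducible base. So the monodromy is doubly transitive on the $a$-th set.

Next fix a general $y_0\in\Gamma_a$, and consider the members of $P$ tangent to $\Gamma_a$ at $y_0$. Contact of order three at $y_0$, or tangency to one of the curves at a point of $Z$, is one more linear condition. Tangency at another given point of a curve is two more. So a general such member has one double point on $\Gamma_a$ and is otherwise transversal to all the curves. The universal divisor in $P\times\Gamma_a$ is smooth at this double point, hence locally irreducible. Therefore the local monodromy contains a transposition of the $a$-th set which is trivial on the others. By double transitivity, the conjugates of these transpositions generate the product.

So the torsor is geometrically irreducible. It is defined by equations of bounded number and degree, and the Lang--Weil estimate \cite{LW} gives the formula. The extra conditions hold outside a hypersurface of bounded degree in $P$, which has $O(Q^{r-|Z|-1})$ rational points.
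\end{proof}

\begin{para}\label{Psi}
Put $m=e-j\ge1$, and let $W$ be the intersection of the members of $E_J$. Until \ref{end}, a {\it tuple} means a good tuple of non-special members defined over $\F_Q$. A {\it point of} a tuple is a point of $Y^\circ(\F_Q)$ which lies on $W$ and on all its members. An $m$-tuple $A$ is {\it split} if its intersection with $W$ is transversal and consists of $n$ such points. We write $A_{\hat\imath}$ for $A$ with the $i$-th member omitted.

Let $\Psi$ be the space of real functions $\psi(A_1,\dots,A_{m-1};y)$ of an $(m-1)$-tuple and a point of it, which are alternating in the tuple and satisfy
$$(*)\qquad\sum_{i=1}^m(-1)^{i-1}S_i(A)=0\ \text{ for all split }A,\qquad
S_i(A):=\sum_{y\text{ point of }A}\psi(A_{\hat\imath};y).$$
Let $\|\psi\|^2$ be the sum of the squares of the values of $\psi$. The space $\Psi$ contains the following functions.

(a) For $m\ge2$, the functions $\sum_i(-1)^{i-1}\chi(A_1,\dots,\widehat{A_i},\dots,A_{m-1};y)$, with $\chi$ alternating.

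(b) The alternating functions which, for each tuple, are equal to a constant $v_a$ on each component $\Gamma_a$ of $W\cap A_1\cap\dots\cap A_{m-1}$, with $\sum_an_av_a=0$. Here $n_a=\deg\Gamma_a$.
\end{para}

\begin{lem}\label{L2}
For large $Q$, the space $\Psi$ is spanned by {\rm(a)} and {\rm(b)}.
\end{lem}

\begin{proof}
Let $\psi\in\Psi$ be orthogonal to (a) and (b). We show that, with sums over split tuples,
$$(1)\quad\sum_AS_1(A)^2\ge cQ^{r-1}\|\psi\|^2,\qquad
(2)\quad\sum_AS_1(A)S_i(A)=O(Q^{r-5/4})\|\psi\|^2\quad(i>1),$$
where $c>0$ is a constant. Multiplying $(*)$ by $S_1(A)$ and summing, we then get $\psi=0$.

{\it Proof of $(1)$.} Fix $A_2,\dots,A_m$, and write $\psi(y)$ for $\psi(A_2,\dots,A_m;y)$. Let $\sigma_a$ be the sum of $\psi(y)$ over the points on the component $\Gamma_a$. Orthogonality to (b) says that $(\sigma_a)_a$ is proportional to $(n_a)_a$. Hence $\sigma_a\sigma_b\ge0$. Put $\gamma=\prod_a1/n_a!$. Expand the square and apply Lemma \ref{count} with $|Z|=1,2$. Since each curve has $O(Q)$ points, we get
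\begin{align*}
\sum_{A_1}S_1(A)^2={}&\gamma Q^{r-1}\sum_an_a\sum_{y\in\Gamma_a}\psi(y)^2
+\gamma Q^{r-2}\sum_{a,b}n_a(n_b-\delta_{ab})\sigma_a\sigma_b\\
&+O(Q^{r-3/2})\sum_y\psi(y)^2.
\end{align*}
The middle term is $\ge0$. Summing over $A_2,\dots,A_m$ gives (1).

{\it Proof of $(2)$.} By alternation, we may assume $i=2$. Fix $A_3,\dots,A_m$ and omit them from the notation. It suffices to prove (2) for this part of the sum, with the corresponding part of $\|\psi\|^2$.

Let $\Sigma=W\cap A_3\cap\dots\cap A_m$. Its components $\Sigma_a$ are smooth surfaces, disjoint on $Y^\circ$, say of degrees $n_a$. From now on $A,A',B$ denote single members which extend $(A_3,\dots,A_m)$ to a tuple. Each $A\cap\Sigma_a$ is a smooth geometrically irreducible curve. Let $\sigma_a(A)$ be the sum of $\psi(A;y)$ over its points. Orthogonality to (a) gives
$$(3)\qquad\sum_{A\ni y}\psi(A;y)=0\ \text{ for each }y,\qquad\text{hence}\quad\sum_A\sigma_a(A)=0.$$
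Write $A\sim B$ if $(A,B,A_3,\dots,A_m)$ is split. The sum to be estimated is $\sum_{B,x}\psi(B;x)G(B,x)$, where
$$G(B,x)=\sum_{A\ni x,\ A\sim B}\ \sum_{y\in A\cap B\cap\Sigma}\psi(A;y).$$
By the Cauchy--Schwarz inequality, it suffices to prove $\|G\|^2=O(Q^{2r-5/2})\|\psi\|^2$.

Fix a point $x$, lying on $\Sigma_b$ say. Put $\kappa(x)=1$, and $\kappa(y)=(n_a-\delta_{ab})/Q$ for $y\in\Sigma_a$, $y\ne x$. Let $\Phi_x$ be the set of pairs $(A,y)$ with $x,y\in A$. Its total $\kappa$-mass is $O(Q^{r-1})$. We have
$$\sum_{B\ni x}G(B,x)^2=\sum_{(A,y),(A',y')\in\Phi_x}\psi(A;y)\psi(A';y')\,\nu,$$
where $\nu$ is the number of $B\ni x,y,y'$ with $A\sim B$ and $A'\sim B$. Define a symmetric kernel $\eta$ on $\Phi_x$ by
$$\nu=(\gamma n_b)^2Q^{r-1}\bigl(\kappa(y)\kappa(y')+\eta\bigr),\qquad\gamma=\prod_a1/n_a!.$$
Call two pairs {\it exceptional} if $A\cap\Sigma$ and $A'\cap\Sigma$ have a common component, or if $y$ or $y'$ lies in $(A\cap A')\setminus\{x\}$. For non-exceptional pairs, Lemma \ref{count} gives $\eta=O(Q^{-1/2})\kappa(y)\kappa(y')$.

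Fix $(A,y)$. The exceptional $(A',y')$ have total $\kappa$-mass $O(Q^{r-2})$. Indeed, $O(Q^{r-2})$ members $A'$ through $x$ contain a component of $A\cap\Sigma$ or a given second point. For any other $A'$, at most $n$ points $y'\ne x$ are exceptional. For exceptional pairs we use the trivial bound $\nu=O(Q^{r-|\{x,y,y'\}|})$. It gives $\eta=O(\kappa(y)\kappa(y'))$ unless $y=y'\ne x$. In that case it gives $\eta=O(\kappa(y))$, and there are $O(Q^{r-2})$ choices of $A'$. Altogether,
$$\sum_{(A',y')}|\eta|=O(Q^{r-3/2})\,\kappa(y).$$
Using $2|\psi\psi'|\le\psi^2+\psi'^2$, we obtain
$$\sum_{B\ni x}G(B,x)^2=O(Q^{r-1})\Bigl(\sum_{\Phi_x}\kappa\psi\Bigr)^2+O(Q^{2r-5/2})\sum_{\Phi_x}\kappa\psi^2.$$

Now sum over $x$. For a fixed $(A,y)$, the weights $\kappa(y)$ for the various $x\in A$ add up to $O(1)$. So the last term contributes $O(Q^{2r-5/2})\|\psi\|^2$.

By (3), $\sum_{\Phi_x}\kappa\psi$ is a linear combination, with coefficients $O(Q^{-1})$, of the sums $\sum_{A\ni x}\sigma_a(A)$. For a function $\sigma$ on $\mathbb P^r(\F_Q)$ with sum zero, counting the hyperplanes $H$ through one and through two points gives
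$$\sum_H\Bigl(\sum_{A\in H}\sigma(A)\Bigr)^2=Q^{r-1}\sum_A\sigma(A)^2.$$
We apply this to $\sigma_a$, extended by zero to $|L|(\F_Q)$. Distinct $x$ define distinct hyperplanes, and $\sum_A\sigma_a(A)^2=O(Q)\|\psi\|^2$. So the first term contributes $O(Q^{2r-3})\|\psi\|^2$. This proves (2).
\end{proof}

\begin{para}\label{end}
We finish the proof of Proposition \ref{step}.

For each $y\in(W\cap Y^\circ)(\F_Q)$, choose $B_y\in|L|(k)$ through $y$, general with respect to the finitely many tuples over $\F_Q$. Put
$$\psi(A_1,\dots,A_{m-1};y)=\varphi(E_J,B_y,A_1,\dots,A_{m-1};y).$$
Let $(E_J,A;y)$ be a corner, with $A$ an $m$-tuple and $y$ a point of it. Apply \ref{chains} (i) to $(E_J,B_y,A)$. The terms which omit a special member vanish by assumption. Hence
$$(4)\qquad\varphi(E_J,A;y)=\sum_i(-1)^{i-1}\psi(A_{\hat\imath};y).$$

Next choose $H_1,\dots,H_e\in|L|(k)$, general with respect to all tuples over $\F_Q$. For a split $A$, apply \ref{chains} (ii) with $(A_i^0)_i=(E_J,A)$ and $A_i^1=H_i$. The terms in which a special member is replaced vanish by assumption. A term in which $A_i$ is replaced depends only on $A_{\hat\imath}$. After antisymmetrizing, we find an alternating function $c$ on $(m-1)$-tuples such that
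$$\sum_y\varphi(E_J,A;y)=\sum_i(-1)^{i-1}c(A_{\hat\imath})\quad\text{for all split }A.$$
By (4), this means that $\psi-c/n\in\Psi$. By Lemma \ref{L2}, $\psi$ is the sum of a function of type (a) and a function which depends on $y$ only through its component. A function of type (a) contributes nothing to (4). Hence the linear equations $\varphi=\delta v$ for the corners $(E_J,A;y)$ defined over $\F_Q$ have a solution $v$.

Any finite set of corners is defined over arbitrarily large finite fields. A system of linear equations over $\R$, each involving finitely many unknowns, is solvable if all its finite subsystems are. So there is a $v$ which works for all corners $(E_J,A;y)$ over $k$. This proves Proposition \ref{step}, and hence Proposition \ref{symbol}. \qed
\end{para}

\end{document}
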